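\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{euscript}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ld}{\operatorname{ld}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
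\newcommand{\Hb}{H_{\rm bulk}}
\newcommand{\Hv}{H_{\rm vac}}
\newcommand{\xp}{x_\parallel}

\begin{document}

\title{Edge states of sharply terminated crystals along irrational edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one electron in a two-dimensional crystal from which all atoms on one side of a line of irrational slope have been removed. The Hamiltonian is a Schr\"odinger operator on $L^2(\R^2)$. Its potential is a sum of translates of an exponentially decaying atomic potential $V$ of arbitrary depth, and any periodic magnetic field, for example a zero or constant one, is allowed. We prove a converse to the bulk-edge correspondence. For every irrational slope and generic $V$, at almost every energy in a gap with Hall conductance $\nu$ there are exactly $|\nu|$ independent {\it edge states}, and they all travel in the same direction. If $\nu=0$, the edge spectrum in the gap is empty or a Cantor set of Lebesgue measure zero, and the total width of the edge bands of approximating rational edges tends to zero. The genericity condition places no restriction on the bulk Hamiltonian.
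\end{abstract}

\maketitle

\section{Introduction}

When a crystal is cut, its boundary may support {\it edge states}: solutions of the Schr\"odinger equation which extend along the cut and decay away from it. Some edge states are forced by topology. In a spectral gap of the bulk, the bulk-edge correspondence identifies the number of right-moving states minus the number of left-moving states with the Hall conductance, or Chern number, $\nu$ \cite{EG,EGS,KSB}. Other edge states owe their existence to the direction of the edge and to the atoms which are left on it. The standard example is graphene, whose zigzag edge states were constructed for the continuum model by Fefferman and Weinstein \cite{FW}.

If the edge is parallel to a lattice vector, then Floquet-Bloch theory applies along it. Edge states form bands, and every band which is not flat conducts, whether or not it is topological. Almost every direction, however, is {\it irrational}. The outermost atoms then form an aperiodic staircase and there is no parallel quasi-momentum. Fefferman, Fliss and Weinstein \cite{FFW} asked whether such an edge supports bounded states which decay into the bulk, how these are related to the states of rational edges, how wave-packets evolve, and what happens in a magnetic field.

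{\it This article treats these questions for continuum crystals, at energies in a gap. We show that a generic sharp termination along an irrational line has exactly the conducting channels which topology requires, and no others.}

\subsection{Mathematical setup}

Let $\Lambda\subset\R^2$ be a lattice. The {\it atomic sites} form a $\Lambda$-invariant set $\LL$ with $0\in\LL\subset q^{-1}\Lambda$ for some integer $q\ge1$. Examples are $\Lambda$ itself and the honeycomb structure ($q=3$).

Let $A$ be a smooth real vector potential whose curl is $\Lambda$-periodic. The flux per cell may be any real number. Put
\[
\nabla_A=\nabla-iA,\qquad \Hv=-\nabla_A^2+V_{\rm vac},
\]
where $V_{\rm vac}$ is real, continuous and $\Lambda$-periodic. A true vacuum corresponds to $V_{\rm vac}=0$.

Fix $a>0$. The {\it atomic potential} $V$ belongs to the separable Banach space
\[
\cV=\big\{V\in C(\R^2;\R):\ e^{a|x|}V(x)\to0\ \text{as}\ |x|\to\infty\big\},\qquad \|V\|_\cV=\sup e^{a|x|}|V(x)|.
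\]
For $\Gamma\subset\LL$ we set
\begin{equation}\label{HGamma}
V_\Gamma(x)=\sum_{v\in\Gamma}V(x-v),\qquad H_\Gamma=\Hv+V_\Gamma,\qquad \Hb=H_\LL .
\end{equation}
Let $\cW\subset\cV$ be the closed span of the functions $w(\cdot-v)-w$, with $w\in C_c(\R^2;\R)$ and $v\in\Lambda$. Adding an element of $\cW$ to $V$ does not change $\Hb$. Thus a coset $V_*+\cW$ describes different terminations of one and the same crystal.

Let $(e,n)$ be a positively oriented orthonormal basis, and write $\xp=e\cdot x$, $x_\perp=n\cdot x$. The {\it cuts} of level $s\in\R$ are the sets
\[
\Gamma(s)=\{v\in\LL: v_\perp\ge s\},\qquad \Gamma(s+)=\{v\in\LL: v_\perp> s\}.
\]
The {\it edge Hamiltonians} are the operators $H_\Gamma$ with $\Gamma$ a cut. The zigzag Hamiltonian of \cite{FW} has this form, with $\LL=\Lambda$ and $V$ a pair of wells. From now on the direction is assumed {\it irrational}:
\[
v_\perp\neq0\quad\text{for all } v\in\Lambda\setminus\{0\}.
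\]
All cuts then give the same spectrum (Section \ref{limits}), which we denote by $\Sigma(V)$.

A {\it gap} is a connected component $\cG$ of $\R\setminus(\sigma(\Hb)\cup\sigma(\Hv))$. Fix a smooth nondecreasing function $\theta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $H=\Hb$ or $\Hv$, let $P_F$ be the spectral projection of $H$ onto the energies below $\cG$. The {\it Hall conductance} is
\begin{equation}\label{Hall}
\nu(H)=2\pi i\,\Tr P_F\big[[P_F,\theta(\xp)],[P_F,\theta(x_\perp)]\big],\qquad \nu=\nu(\Hb)-\nu(\Hv).
\end{equation}
It is an integer, unchanged when the switch functions are translated \cite{ASS,EGS}. It vanishes in the absence of a magnetic field.

An {\it edge state} of energy $E\in\R$ is a solution of $H_\Gamma\Psi=E\Psi$ such that, for some $c,C>0$,
\begin{equation}\label{edge-state}
|\Psi(x)|\le Ce^{-c|x_\perp|}\ \ \text{on }\R^2,\qquad \inf_{y\in\R}\int_{|\xp-y|\le2}|\Psi|^2\,dx>0 .
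\end{equation}
Its {\it current} is $\langle\Psi,i[H_\Gamma,\theta(\xp-y)]\Psi\rangle$. Integration by parts shows that the current does not depend on $y$.

Finally, a subset of $\cV$ is called {\it thin} if it is contained in a countable union of hypersurfaces of the form
\[
\{V\in\mathscr{O}:\ \beta(V)=0,\ \ d\beta(V)|_\cW\ne0\},
\]
where $\mathscr{O}\subset\cV$ is open and $\beta:\mathscr{O}\to\R$ is real analytic. A thin set is meager in $\cV$, and it is also meager in {\it every} coset $V_*+\cW$.

\subsection{Main results}

\begin{theorem}[Exact count of edge states]\label{main}
Fix $\Lambda$, $\LL$, $\Hv$, $a$ and an irrational direction. There is a thin set $\cE\subset\cV$ with the following property. If $V\notin\cE$, then every gap $\cG$ contains an open set $\cG_0$, with $\cG\setminus\cG_0$ of Lebesgue measure zero, such that for every cut $\Gamma$:
\begin{enumerate}
\item For each $E\in\cG_0$, the polynomially bounded solutions of $H_\Gamma\Psi=E\Psi$ form a space of dimension exactly $|\nu|$. Every non-zero element of this space is an edge state, and its current is non-zero and has the sign of $\nu$.
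\item If $\nu=0$, then $\sigma(H_\Gamma)\cap\cG_0=\emptyset$. Hence the spectrum of $H_\Gamma$ in $\cG$ has Lebesgue measure zero, and it has no absolutely continuous part.
\item If $\nu\ne0$, then the spectrum of $H_\Gamma$ in $\cG_0$ is purely absolutely continuous, of constant multiplicity $|\nu|$. Moreover, for all $\xi\in\operatorname{Ran}{\bf 1}_{\cG_0}(H_\Gamma)$ and $y\in\R$,
\[
\big\|{\bf 1}_{\{\nu\xp\le y\}}\,e^{-itH_\Gamma}\xi\big\|\to0\qquad\text{as }t\to+\infty .
\]
\end{enumerate}
\end{theorem}

No Diophantine condition and no asymptotic regime is assumed. The next result describes the edge spectrum which remains when $\nu=0$.

\begin{theorem}[Cantor spectrum and collapse of edge bands]\label{cantor}
In the setting of Theorem \ref{main}, let $V_*\in\cV$ be arbitrary and let $\cG$ be a gap for $V_*$ with $\nu=0$.
\begin{enumerate}
\item For $V$ in a residual subset of $V_*+\cW$, the set $\Sigma(V)\cap\cG$ has measure zero and has no isolated points.
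\item For each open interval $I\subset\cG$, the set of $V\in V_*+\cW$ with $\Sigma(V)\cap I\neq\emptyset$ is open and non-empty.
\item Let $V\in(V_*+\cW)\setminus\cE$, and let $\Gamma_j$ be cuts in arbitrary (for instance rational) directions $n_j\to n$. Then $|\sigma(H_{\Gamma_j})\cap\cG|\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}[Depth of the wells]
For $V$ in a residual subset of $\cV$, Theorem \ref{main} applies to $\lambda^2V$ for all but countably many $\lambda$. Indeed, $\cE$ is covered by the zero sets of countably many analytic functions $\beta_i\not\equiv0$, each defined on a ball. The condition that no positive rational multiple of $V$ lies in one of these zero sets is residual. Under this condition each function $t\mapsto\beta_i(tV)$, $t>0$, has isolated zeros.
\end{remark}

\begin{remark}[Graphene-like structures]
The theorems apply to a honeycomb whose Dirac point has been opened by making the two sublattices inequivalent. Here $\nu=0$, so a generic irrational edge has no absolutely continuous spectrum in the gap. They also apply to every gap of graphene in a constant magnetic field. The atoms may be required to have the rotation and inversion symmetries imposed in \cite{FW}; see Remark \ref{symmetric}.
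\end{remark}

\begin{remark}[Limitations]
We do not know whether $\cE$ can be taken empty. For a prescribed $V$, such as a well supported in a small disc, we obtain the conclusions only after an arbitrarily small change of $V$. Proposition \ref{no-back}, which holds for all $V$, shows what a failure would require. We say nothing about energies in the bulk spectrum, such as the Dirac energy of pristine graphene. We also do not determine the spectral type on the null set $\cG\setminus\cG_0$.
\end{remark}

\subsection{Relation to previous work}

The model \eqref{HGamma} is taken from \cite{FW}, where the zigzag edge is analyzed for deep wells. All rational edges of nearest neighbor graphene are studied in \cite{FFW}. The questions recalled above were posed there for tight-binding models; our results concern their continuum counterparts.

Two other kinds of irrational interface have been investigated. When the medium itself is cut along a straight line, by a Dirichlet condition or a grain boundary, edge spectrum tends to fill the gaps \cite{HK,Gontier}. For slowly varying domain walls, Amenoagbadji and Weinstein \cite{AW} construct approximate quasiperiodic edge states with energies dense in the gap, and announce exact ones for Diophantine slopes. Theorem \ref{main}(2) shows that a termination which keeps or removes whole atoms behaves in the opposite way.

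For $\nu\ne0$, absolutely continuous edge spectrum has been obtained by positive commutators for perturbed Landau Hamiltonians \cite{FGW}, and by index arguments in great generality \cite{BW,DSZ,BY}. An index gives no upper bound on the number of channels, and no information when $\nu=0$. The upper bound is the new content of Theorem \ref{main}.

Zero measure spectrum is known for one-dimensional Schr\"odinger operators with Sturmian and related potentials \cite{BIST,DL,DFG,LSS}, and for certain metric graphs \cite{BS}. The proofs rest on $2\times2$ transfer matrices and on Kotani's theorems \cite{K84,K89}. Our operator has no finite dimensional transfer matrix, and even on a strip the determinism argument of \cite{KS} needs all Lyapunov exponents to vanish. See \cite{WXZ} for recent work on long-range operators.

We borrow several ideas from the one-dimensional theory. Conjugation by $e^{\kappa\xp}$ is the imaginary gauge field of \cite{HN}, whose relation to the Thouless formula is developed in \cite{GK,WWYZ}. Lemma \ref{spacing} is Boshernitzan's condition, and Proposition \ref{regular} plays the role of the uniformity theorem of Damanik and Lenz \cite{DL}. Its proof, by corners of a convex function, is modeled on Avila's quantized acceleration \cite{Avila}. Proposition \ref{kotani} is a version of Kotani's theorem that vanishing exponents imply absence of reflection.

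\subsection{Outline of the paper}

\begin{enumerate}
\item[] Section \ref{prelim} introduces the inverses $G^\pm(z)$ of $H_\Gamma-z$ in spaces with a small exponential weight along the edge.
\item[] Section \ref{three} states three propositions about them. The first two say that $G^\pm(E)$ exist for almost every $E$ and determine the real part of the resolvent. The third is the bulk-edge correspondence.
\item[] Section \ref{back} shows that one atom added to the edge cannot scatter a right-moving state into a left-moving state. If both kinds of state exist, this is a non-trivial analytic condition on $V$.
\item[] Sections \ref{proof-main} and \ref{proof-cantor} deduce Theorems \ref{main} and \ref{cantor}.
\item[] Section \ref{det} constructs a determinant per unit length of the edge. It replaces transfer matrices in Sections \ref{proof-regular} and \ref{proof-kotani}, where the first two propositions of Section \ref{three} are proved. Appendix \ref{appendix} proves the third.
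\end{enumerate}

\subsection{Notation}

\begin{enumerate}
\item $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\R^2)$; the inner product is linear in its second argument. $L^2_c$ consists of the compactly supported elements.
\item $U_v$, $v\in\Lambda$, are the magnetic translations $(U_v\psi)(x)=e^{i\gamma_v(x)}\psi(x-v)$, which commute with $\nabla_A$. The product $U_vU_{v'}$ is a constant multiple of $U_{v+v'}$.
\item $Q$ is a period parallelogram of $\Lambda$ containing $0$, and $\chi_v$ is the indicator function of $Q+v$.
\item $\theta_y(x)=\theta(\xp-y)$, $\ j_y=i[\Hv,\theta_y]$, and $S_y=\{x:|\xp-y|\le2\}$.
\item $G_\Gamma(z)=(H_\Gamma-z)^{-1}$ on $L^2(\R^2)$. The subscript $\Gamma$ is often omitted.
\item $L^2_\kappa=\{\psi: e^{\kappa\xp}\psi\in L^2\}$ and $\cH_\eps=\{\psi: e^{-\eps|\xp|}\psi\in L^2\}$.
\end{enumerate}

\section{Cuts, an energy estimate and weighted resolvents}\label{prelim}

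\subsection{Limits of cuts}\label{limits}

We have $U_vH_\Gamma U_v^*=H_{\Gamma+v}$ and $\Gamma(s)+v=\Gamma(s+v_\perp)$. Write $\Gamma_j\to\Gamma$ if these sets agree on any given bounded set for large $j$. Then $V_{\Gamma_j}\to V_\Gamma$ boundedly and locally uniformly, so the resolvents converge strongly.

A line $x_\perp=s$ contains at most one site. Hence any sequence of cuts with bounded levels has a subsequence which converges to a cut. Cuts of level $s'$ converge to $\Gamma(s)$ as $s'\uparrow s$, and to $\Gamma(s+)$ as $s'\downarrow s$. Since $\{v_\perp:v\in\Lambda\}$ is dense in $\R$,
\begin{equation}\label{minimal}
\text{every cut is a limit of $\Lambda$-translates of any other cut.}
\end{equation}
In particular $\sigma(H_\Gamma)$ does not depend on the cut.

We use local elliptic estimates without further comment. Thanks to the $U_v$, their constants do not depend on the location or on the cut.

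\begin{lemma}\label{spacing}
There are $c_0>0$ and arbitrarily large $\ell$ with the following property. If $u,u'\in q^{-1}\Lambda$ are distinct and $|u_\parallel-u'_\parallel|\le8\ell$, then $|u_\perp-u'_\perp|>c_0/\ell$.
\end{lemma}

\begin{proof}
Let $m(R)=\min\{|u_\perp|: u\in q^{-1}\Lambda\setminus\{0\},\ |u_\parallel|\le R\}$. This is a positive nonincreasing step function which tends to zero. At a jump $R$, the minimizers before and after the jump are linearly independent, and their determinant is at most $2R\,m(R-)$ in absolute value. So $m(R/2)\ge m(R-)\ge |Q|/(2q^2R)$. Take $\ell=R/16$.
\end{proof}

\subsection{An absorbing layer}

Fix $V\in\cV$, a gap $\cG$ and a compact interval $K\subset\cG$. Given $\rho>0$ and a finite rank orthogonal projection $p$ in $L^2(Q)$, define, for a cut $\Gamma$ of level $s$,
\begin{equation}\label{PT}
P=P_s=\sum_{v\in\Lambda,\ |v_\perp-s|\le\rho}U_v\,p\,U_v^*,\qquad T=H_\Gamma-z-iP .
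\end{equation}
The term $-iP$ absorbs the waves of bounded energy near the edge.

\begin{lemma}\label{layer}
There are $\rho_0$, $p_0$, $C$ and $0<\kappa_0<\min(a,\dist(K,\R\setminus\cG))$ such that the following holds for all $\rho\ge\rho_0$, all $p\ge p_0$, all cuts, and all $z\in\C$ with $\dist(z,K)<\kappa_0$. The operator $T$ is invertible, and
\begin{equation}\label{CT}
\|\chi_uT^{-1}\chi_v\|\le Ce^{-\kappa_0|u-v|},\qquad u,v\in\Lambda .
\end{equation}
The same kernel inverts $T$ on $L^2_\kappa$ for $|\kappa|<\kappa_0$.
\end{lemma}

\begin{proof}
Let $z=E\in K$ and $\eta_\pm=\theta(\pm(x_\perp-s)/R-1)$. Up to a potential of size $O(e^{-aR/2})$, the operator $H=H_\Gamma$ equals $\Hb$ on the support of $\eta_+$ and $\Hv$ on the support of $\eta_-$. Also $\|\nabla_A\psi\|\le C(\|(H-E)\psi\|+\|\psi\|)$. Since $E$ lies in a gap,
\[
\|\eta_+\psi\|+\|\eta_-\psi\|\le C\|(H-E)\psi\|+CR^{-1}\|\psi\| .
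\]
Fix $R$ large and put $\rho_0=2R+\operatorname{diam}Q$. By Rellich's theorem we can choose $p_0$ so that $\|(1-p_0)\psi\|_{L^2(Q)}$ is at most a small multiple of $\|\psi\|_{L^2(Q)}+\|\nabla_A\psi\|_{L^2(Q)}$. Summing over the cells which meet $\{|x_\perp-s|\le 2R\}$ gives
\[
\|\psi\|\le C\big(\|(H-E)\psi\|+\|P\psi\|\big),
\]
with $C$ independent of $\rho\ge\rho_0$ and $p\ge p_0$. Now $\|P\psi\|^2=|\Im\langle\psi,T\psi\rangle|\le\|\psi\|\|T\psi\|$, and $\|(H-E)\psi\|\le\|T\psi\|+\|P\psi\|$. Hence $\|\psi\|\le C\|T\psi\|$. The same holds for $T^*$, so $T$ is invertible.

Conjugation by $e^{\zeta\cdot x}$, with $\zeta\in\C^2$ small, changes $T$ by an operator of relative bound $O(|\zeta|)$. This bound is uniform in $\rho$ and $p$, because $P$ acts cell by cell. So invertibility persists for small $\zeta$ and $z-E$, and the Combes-Thomas argument \cite{CT} gives the remaining assertions.
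\end{proof}

By \eqref{CT} and Schur's test,
\begin{equation}\label{weights}
\|e^{\phi}T^{-1}e^{-\phi}\|\le C\quad\text{for all real $\phi$ with Lipschitz constant at most }\kappa_0/2 .
\end{equation}
Applying $T^{-1}T$ to cutoffs of $\psi$ and passing to the limit, we also get
\begin{equation}\label{reproduce}
(H-z)\psi=0,\quad e^{-\kappa_0|x|/2}\psi\in L^2\qquad\Longrightarrow\qquad \psi=-iT^{-1}P\psi .
\end{equation}
Until Section \ref{proof-kotani} we may take $\rho=\rho_0$ and $p=p_0$.

\subsection{Weighted resolvents}

For real $\kappa$ let
\[
H^\kappa_\Gamma=e^{\kappa\xp}H_\Gamma e^{-\kappa\xp}=H_\Gamma+2\kappa\,e\cdot\nabla_A-\kappa^2,
\]
with the domain of $\Hv$. Its adjoint is $H_\Gamma^{-\kappa}$.

\begin{definition}
A number $\eps>0$ is {\it regular} at $z\in\C$ if $H_\Gamma^{\eps}-z$ and $H_\Gamma^{-\eps}-z$ have inverses which are bounded uniformly over all cuts $\Gamma$. In that case $G^\pm_\Gamma(z)$ denotes the inverse of $H_\Gamma-z$ on $L^2_{\pm\eps}$.
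\end{definition}

Regularity is an open condition on $(V,z,\eps)$, and it holds at $z$ if and only if it holds at $\bar z$. The operators $G^\pm$ are analytic in $z$ and $V$, and $G^+(z)^*=G^-(\bar z)$. They transform under the $U_v$ as $G$ does, and they converge strongly when $\Gamma_j\to\Gamma$. Note that $G^+\xi$ decays as $\xp\to+\infty$ and may grow as $\xp\to-\infty$, while the reverse holds for $G^-\xi$.

Let
\[
N_\Gamma(z)=\{\psi\in\cH_\eps:(H_\Gamma-z)\psi=0\}.
\]

\begin{lemma}\label{center}
Let $\dist(z,K)<\kappa_0$, let $\eps<\kappa_0/4$ be regular at $z$, and let $\Gamma$ have level $s$. Then $N_\Gamma(z)$ is finite dimensional. For each $y\in\R$, the operator
\begin{equation}\label{Pi}
\Pi_y(z)=\big(G^-(z)-G^+(z)\big)[H,\theta_y]
\end{equation}
is a bounded projection of $\cH_\eps$ onto $N_\Gamma(z)$, analytic in $z$. For $\psi\in N_\Gamma(z)$,
\begin{equation}\label{apriori}
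\big\|e^{\eps|x_\perp-s|-\eps|\xp-y|}\psi\big\|\le C\,\|\psi\|_{L^2(S_y\cap\{|x_\perp-s|\le C\})},
\end{equation}
with $C$ independent of $y$. Every polynomially bounded solution belongs to $N_\Gamma(z)$.
\end{lemma}

\begin{proof}
The commutator $[H,\theta_y]$ is a first order operator supported in $y\le\xp\le y+1$, and $(H^{\pm\eps}-z)^{-1}\nabla_A$ is bounded. So $\Pi_y$ is bounded and analytic, and it maps into $N_\Gamma(z)$. If $\psi\in N_\Gamma(z)$, then $\theta_y\psi\in L^2_{-\eps}$ and $(1-\theta_y)\psi\in L^2_\eps$. Therefore
\[
\theta_y\psi=G^-[H,\theta_y]\psi,\qquad (1-\theta_y)\psi=-G^+[H,\theta_y]\psi .
\]
This gives $\Pi_y\psi=\psi$ and $\|e^{-\eps|\xp-y|}\psi\|\le C\|\psi\|_{L^2(S_y)}$.

By \eqref{reproduce} and \eqref{weights}, the factor $e^{\eps|x_\perp-s|}$ may be inserted on the left of the last inequality. The part of $S_y$ far from the edge can then be absorbed, which proves \eqref{apriori}. Finite dimensionality follows from \eqref{apriori} and Rellich's theorem. If $\psi$ is a polynomially bounded solution, then $P\psi\in\cH_\eps$, and so $\psi\in\cH_\eps$ by \eqref{reproduce} and \eqref{weights}.
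\end{proof}

\section{Three properties of the edge Hamiltonian}\label{three}

The following propositions hold for every $V\in\cV$. They are proved in Section \ref{proof-regular}, Section \ref{proof-kotani} and Appendix \ref{appendix}, respectively.

\begin{proposition}[Small weights are regular]\label{regular}
For almost every $E\in K$, all but finitely many $\eps\in(0,\kappa_0/4)$ are regular at $E$.
\end{proposition}

Call a pair $(\cD,\eps)$ {\it admissible} if $\cD\subset\{\dist(z,K)<\kappa_0\}$ is an open disc with real center, and $\eps<\kappa_0/4$ is regular at each point of $\cD$. For such a pair put $\cD_\pm=\cD\cap\{\pm\Im z>0\}$ and
\[
Z(\cD,\eps)=\{E\in\cD\cap\R:\ \text{every }\eps'\in(0,\eps]\text{ is regular at }E\}.
\]
This is a $G_\delta$ set.

\begin{proposition}[Real part of the resolvent]\label{kotani}
Let $(\cD,\eps)$ be admissible, let $\Gamma$ be any cut, and let $\xi,\xi'\in L^2_c$. For almost every $E\in Z(\cD,\eps)$,
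\[
\big\langle\xi',\big(G_\Gamma(E+i0)+G_\Gamma(E-i0)\big)\xi\big\rangle=\big\langle\xi',\big(G^+_\Gamma(E)+G^-_\Gamma(E)\big)\xi\big\rangle .
\]
\end{proposition}

\begin{proposition}[Bulk-edge correspondence]\label{bec}
Let $f\in C_c^\infty(\cG)$ with $\int f=1$, and put $\eta_R=\theta(x_\perp+R)-\theta(x_\perp-R)$. For every cut $\Gamma$, the operator $f(H_\Gamma)j_0\eta_R$ extends to a trace class operator, and
\[
\lim_{R\to\infty}2\pi\Tr\big(f(H_\Gamma)\,j_0\,\eta_R\big)=\nu .
\]
\end{proposition}

\section{Backscattering by a single atom}\label{back}

Consider the cuts $\Gamma(0)$ and $\Gamma(0+)$, which differ by the site at the origin. In this section unprimed operators refer to $\Gamma(0)$ and primed operators to $\Gamma(0+)$. Thus $H=H'+V$.

If $\eps\le a/4$ is regular at a non-real $z$, set
\[
R(z)=G(z)-G^+(z),\qquad L(z)=G(z)-G^-(z).
\]
Both operators map $L^2_\eps\cap L^2_{-\eps}$ into $N(z)$, and $L(z)^*=R(\bar z)$. Functions in the range of $R$ are square integrable on $\{\xp\ge0\}$, and those in the range of $L$ are square integrable on $\{\xp\le0\}$. For $\Im z>0$ they represent right-moving and left-moving waves. Multiplication by $V$ maps $\cH_\eps$ into $L^2_\eps\cap L^2_{-\eps}$.

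For $\Im z>0$ and $\xi,\xi'\in L^2_c$, define the {\it backscattering amplitude}
\begin{equation}\label{beta}
\beta(V)=\beta(V;z,\eps,\xi,\xi')=\langle\xi',L'(z)VR(z)\xi\rangle=\langle R'(\bar z)\xi',VR(z)\xi\rangle .
\end{equation}
Its real and imaginary parts are real analytic on the open set of $V\in\cV$ for which $\eps$ is regular at $z$.

\begin{proposition}[Absence of backscattering]\label{no-back}
If $(\cD,\eps)$ is admissible and $Z=Z(\cD,\eps)$ has positive measure, then $\beta(V;z,\eps,\xi,\xi')=0$ for all $z\in\cD_+$ and $\xi,\xi'\in L^2_c$.
\end{proposition}

\begin{proof}
We use the Birman-\`Entina theorem \cite[Section 6.1]{Yafaev}: if $K_1,K_2$ are Hilbert-Schmidt, then $K_1(H-z)^{-1}K_2$ has nontangential limits in Hilbert-Schmidt norm, from both half-planes, at almost every real point. Let $g=e^{-a|x|/2}$. For a bounded interval $I$ the operator $g{\bf 1}_I(H)$ is Hilbert-Schmidt. Hence $gG(z)\xi$ has nontangential limits in $L^2$ almost everywhere.

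Put $\widetilde G=G^++G^--G=G-L-R$. By Proposition \ref{kotani}, tested against a countable dense set,
\begin{equation}\label{swap}
g\,\widetilde G(E\pm i0)\xi=g\,G(E\mp i0)\xi\qquad\text{for a.e. }E\in Z .
\end{equation}
The same holds for the primed operators.

For a pair of operators $X,X'$ write $\mathscr{B}(X)=X'-X-X'VX$. The resolvent identity says that $\mathscr{B}$ vanishes on $G$, on $G^+=G-R$ and on $G^-=G-L$. The function
\[
\langle\xi',\mathscr{B}(\widetilde G(z))\xi\rangle=\langle\xi',(\widetilde G'(z)-\widetilde G(z))\xi\rangle-\langle \widetilde G'(\bar z)\xi',V\widetilde G(z)\xi\rangle
\]
is holomorphic on $\cD_+$. Since $|V|\le Cg^2$, \eqref{swap} shows that its nontangential limit at almost every $E\in Z$ equals the limit of $\langle\xi',\mathscr{B}(G(\bar z))\xi\rangle$, which is zero. By the Luzin-Privalov uniqueness theorem it vanishes on $\cD_+$. Expanding the quadratic term, we find that on $L^2_c$
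\[
0=\mathscr{B}(G-L-R)-\mathscr{B}(G-L)-\mathscr{B}(G-R)+\mathscr{B}(G)=-L'VR-R'VL .
\]
So the function $L'VR\xi=-R'VL\xi$ is square integrable both on $\{\xp\le0\}$ and on $\{\xp\ge0\}$. It solves $(H'-z)\psi=0$ with $z$ non-real. Therefore it vanishes.
\end{proof}

Next we show that $\beta=0$ is a true constraint on $V$ when both kinds of wave are present. At complex energy, both factors in \eqref{beta} grow as $\xp\to-\infty$. Moving a small piece of the atom far to the left therefore has a large effect on $\beta$. Its effect on the resolvents stays bounded, since the pieces moved from different atoms do not pile up.

\begin{proposition}[Transversality]\label{transversal}
Let $(\cD,\eps)$ be admissible and $z\in\cD_+$. If $\psi=R(z)\xi$ and $\psi'=R'(\bar z)\xi'$ are both non-zero, then $d\beta(V)|_\cW\neq0$.
\end{proposition}

\begin{proof}
The derivative of $R_\Gamma$ in a direction $W\in\cV$ is $-GW_\Gamma G+G^+W_\Gamma G^+$. Hence
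\[
\big|d\beta(V)W-\langle\psi',W\psi\rangle\big|\le C\big(\|W_{\Gamma(0)}\|_\infty+\|W_{\Gamma(0+)}\|_\infty\big).
\]
For $W=w(\cdot-v)-w$ the right side is bounded independently of $v\in\Lambda$. Suppose that $d\beta(V)|_\cW=0$. Then
\begin{equation}\label{bounded-product}
\sup_{v\in\Lambda}\Big|\int w(x-v)\,\overline{\psi'(x)}\,\psi(x)\,dx\Big|<\infty\qquad\text{for each }w\in C_c(\R^2;\R).
\end{equation}

Choose $v_j\in\Lambda$ with $|(v_j)_\perp|\le1$ and $y_j=(v_j)_\parallel\to-\infty$. Let $m_j$ and $m_j'$ be the norms of $\psi$ and $\psi'$ in $L^2(S_{y_j})$. Since $\theta_y\psi\in L^2$,
\[
\Im z\ \|\theta_{y_j}\psi\|\le\|(H-z)\theta_{y_j}\psi\|=\|[H,\theta_{y_j}]\psi\|\le Cm_j .
\]
As $z$ is non-real, $\psi\notin L^2$, and so $m_j\to\infty$. In the same way $m_j'\to\infty$.

By \eqref{apriori}, the functions $U_{v_j}^*\psi/m_j$ and $U_{v_j}^*\psi'/m_j'$ are bounded in $L^2_{\rm loc}$, and their norms on a fixed bounded set are bounded below. Along a subsequence they converge in $L^2_{\rm loc}$ to non-zero solutions $\psi_\infty$ and $\psi_\infty'$ of Schr\"odinger equations for limiting cuts. By \eqref{bounded-product}, $\overline{\psi'_\infty}\psi_\infty\equiv0$. Both functions are continuous, so one of them vanishes on an open set. This contradicts unique continuation \cite[Section 17.2]{Hormander}.
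\end{proof}

\begin{remark}[Symmetric atoms]\label{symmetric}
Proposition \ref{transversal}, and with it Theorem \ref{main}, remains valid if $\cV$ and $\cW$ are restricted to functions invariant under a group of rotations preserving $\Lambda$. One sums $w(\cdot-v_j)-w$ over the group. The additional copies of $w(\cdot-v_j)$ lie either in $\{\xp\ge0\}$ or in $\{|x_\perp|\ge|\xp|\}$, for large $j$. On these sets $\psi$ and $\psi'$ are square integrable, on the second by \eqref{apriori}. So the additional terms are bounded.
\end{remark}

\section{Counting edge states; proof of Theorem \ref{main}}\label{proof-main}

\subsection{The exceptional set}

Let $\Xi\subset L^2_c$ be a countable set which contains a dense subset of $L^2$ of every ball about $0$. Let $z$ range over points of the upper half-plane with rational coordinates, $\eps$ over rationals in $(0,a/4]$, and $\xi,\xi'$ over $\Xi$. Define $\cE$ as the union of the sets
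\[
\{V:\ \eps\text{ is regular at }z,\ \ \beta(V;z,\eps,\xi,\xi')=0,\ \ d\beta(V)|_\cW\neq0\}.
\]
Considering $\Re\beta$ and $\Im\beta$ separately shows that $\cE$ is thin.

Fix $V\notin\cE$ and a gap $\cG$, and exhaust $\cG$ by a sequence of compact intervals $K$. Consider the countably many admissible pairs $(\cD,\eps)$ with rational center, radius and $\eps$. By Proposition \ref{regular}, the sets $Z(\cD,\eps)$ cover almost all of $\cG$. So do those among them which have positive measure. We let $\cG_0$ be the union of the corresponding intervals $I=\cD\cap\R$. It suffices to prove the theorem on one such interval.

\subsection{Only one direction of propagation survives}

Let $z\in\cD_+$ have rational coordinates. By Proposition \ref{no-back} and the definition of $\cE$, we have $d\beta(V)|_\cW=0$ for all $\xi,\xi'\in\Xi$. By Proposition \ref{transversal}, either $R(z)=0$ or $R'(\bar z)=0$. By analyticity, either $R\equiv0$ on $\cD_+$ or $R'\equiv0$ on $\cD_-$. By \eqref{minimal}, the same alternative then holds for every cut. Taking adjoints, we conclude that one of the following is true:
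\begin{align*}
\iota=+1:&\qquad G=G^-\ \text{on }\cD_+\quad\text{and}\quad G=G^+\ \text{on }\cD_-;\\
\iota=-1:&\qquad G=G^+\ \text{on }\cD_+\quad\text{and}\quad G=G^-\ \text{on }\cD_- .
\end{align*}

Fix a cut. The matrix elements of $G$ between elements of $L^2_c$ continue analytically across $I$ from either side. By Stone's formula the spectrum in $I$ is purely absolutely continuous, with spectral density
\[
\varrho(E)=\frac{\iota}{2\pi i}\big(G^-(E)-G^+(E)\big).
\]
This is a nonnegative form on $L^2_\eps\cap L^2_{-\eps}$. Formula \eqref{Pi} becomes
\begin{equation}\label{Pi-rho}
\Pi_y(E)=2\pi\iota\,\varrho(E)\,j_y .
\end{equation}
Thus the range of $\varrho(E)$ is $N(E)$. Its dimension $r$ is constant on $I$, being the rank of a continuous family of projections. The spectral multiplicity on $I$ is the rank of $\varrho(E)$, which is $r$.

Take $f\in C_c^\infty(I)$ with $\int f=1$. The coefficients of $j_0\eta_R$ have compact support, and therefore
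\[
2\pi\Tr\big(f(H)j_0\eta_R\big)=\iota\int f(E)\,\Tr\big(\Pi_0(E)\eta_R\big)\,dE\ \longrightarrow\ \iota r\qquad(R\to\infty).
\]
Proposition \ref{bec} gives
\[
\nu=\iota r .
\]
If $\nu=0$, then $\varrho=0$ and $I$ contains no spectrum. This proves part (2) and the first assertion of part (3).

\subsection{The solutions are edge states}

Let $0\ne\Psi\in N(E)$ with $E\in I$. By \eqref{Pi-rho}, its current is
\[
\langle j_0\Psi,\Psi\rangle=2\pi\iota\,\langle j_0\Psi,\varrho\, j_0\Psi\rangle .
\]
If $\xi$ is supported in $S_y$, then $\langle\xi,\varrho\,\xi\rangle\le C\|\xi\|^2$ with $C$ independent of $y$. The Cauchy-Schwarz inequality for $\varrho$ gives
\[
|\langle\xi,\Psi\rangle|^2=4\pi^2|\langle\xi,\varrho\, j_0\Psi\rangle|^2\le C\|\xi\|^2\,\langle j_0\Psi,\varrho\, j_0\Psi\rangle .
\]
It follows that the current is non-zero, that its sign is $\iota$, and that $\sup_y\|\Psi\|_{L^2(S_y)}<\infty$. The upper bound in \eqref{edge-state} now follows from \eqref{apriori}. The lower bound holds because the current is at most $C\|\Psi\|^2_{L^2(S_y)}$ in absolute value, for every $y$. Together with the last assertion of Lemma \ref{center}, this proves part (1).

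\subsection{Dynamics}

Let $\xi=f(H)\xi_0$ with $f\in C_c^\infty(I)$ and $\xi_0\in L^2_c$. Then
\[
\xi(t)=e^{-itH}\xi=\int e^{-itE}f(E)\Psi_E\,dE,\qquad \Psi_E=\varrho(E)\xi_0 .
\]
By Plancherel's theorem and \eqref{Pi-rho},
\[
\int_\R\frac{d}{dt}\langle\xi(t),\theta_y\xi(t)\rangle\,dt=2\pi\int|f|^2\langle\Psi_E,j_y\Psi_E\rangle\,dE=\iota\int|f|^2\langle\xi_0,\Psi_E\rangle\,dE=\iota\|\xi\|^2 .
\]
Since $0\le\theta_y\le1$, the limit of $\langle\xi(t),\theta_y\xi(t)\rangle$ as $t\to+\infty$ must be $\|\xi\|^2$ if $\iota=1$, and $0$ if $\iota=-1$. As $I$, $f$ and $\xi_0$ vary, the vectors $\xi$ span a dense subspace of $\operatorname{Ran}{\bf 1}_{\cG_0}(H)$. This proves part (3), and Theorem \ref{main} is reduced to the propositions of Section \ref{three}.\qed

\section{Cantor spectrum and rational edges; proof of Theorem \ref{cantor}}\label{proof-cantor}

The set $\Sigma(V)$ depends continuously on $V$ in the Hausdorff metric. For $0\le w\in C_c(\R^2)$ and $v\in\Lambda$ with $v_\perp>0$, the element $W=w-w(\cdot-v)$ of $\cW$ satisfies
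\begin{equation}\label{sparse}
W_{\Gamma(s)}=\sum_{u\in\LL,\ s\le u_\perp<s+v_\perp}w(\cdot-u)\ \ge0,\qquad W_{\Gamma(0)}\ge w .
\end{equation}

\medskip\noindent{\it Proof of (1).} For a compact interval $I\subset\cG$ with rational endpoints, let $\mathscr{C}_I$ be the set of $V\in V_*+\cW$ for which $\Sigma(V)\cap I$ is a single interior point $E_0$. By Theorem \ref{main}, it suffices to show that $\mathscr{C}_I$ is nowhere dense.

Let $V\in\mathscr{C}_I$, and let $F_s\ne0$ be the eigenprojection of $H_{\Gamma(s)}$ at $E_0$. Choose $w\ge0$ with $c=\|F_0wF_0\|>0$. Choose $s$ so that the line $x_\perp=s$ contains no site. Then $W_{\Gamma(s)}\to0$ strongly as $v_\perp\downarrow0$. So for a suitable $v$, the compression of $W_{\Gamma(s)}$ to $\operatorname{Ran}F_s$ has spectrum in $[0,c/2]$ at some point. The compression of $W_{\Gamma(0)}$ to $\operatorname{Ran}F_0$ has norm at least $c$.

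By first order perturbation theory for these two cuts, $\Sigma(V+tW)$ contains two distinct interior points of $I$ for all small $t>0$. This is an open condition, so $\mathscr{C}_I$ is nowhere dense.

\medskip\noindent{\it Proof of (2).} The set is open by continuity of $\Sigma$. Let $E\in I\setminus\Sigma(V_*)$, and let $H$ be the Hamiltonian for $V_*$ and $\Gamma(0)$. Put $b=W_{\Gamma(0)}$, with $w\ne0$ in \eqref{sparse}. For suitable constants $c,C,C'>0$ we have $H+C\ge1$ and
\[
G(E)\ge c(H+C)^{-1}-C'(H+C)^{-2}.
\]
Let $0\ne f\in C_c^\infty(\{w>0\})$ and $f_k=e^{ik\xp}f$. As $k\to\infty$,
\[
\langle f_k,(H+C)^{-1}f_k\rangle\ge\frac{\|f\|^4}{\langle f_k,(H+C)f_k\rangle}\ge c'k^{-2},\qquad \|(H+C)^{-1}f_k\|^2=O(k^{-4}).
\]
Hence the top of the spectrum of $b^{1/2}G(E)b^{1/2}$ is a positive number $1/t$. By the Birman-Schwinger principle, $E\in\sigma(H-tb)=\Sigma(V_*-tW)$.

\medskip\noindent{\it Proof of (3).} Suppose that $E\in\cG$ lies in $\sigma(H_{\Gamma_j})$ for infinitely many $j$, and let $R$ be large. Localizing an approximate eigenfunction with a partition of unity, we find unit vectors $\psi_j$, each supported in a ball of radius $R$, with $\|(H_{\Gamma_j}-E)\psi_j\|\le C/R$. Move the balls near the origin by lattice translations.

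A subsequence of the translated sets $\Gamma_j$ converges. The limit is $\LL$, or is empty, or lies between $\Gamma(s+)$ and $\Gamma(s)$ for some $s$, in which case it is a cut. Letting $R\to\infty$ we get $E\in\Sigma(V)\cup\sigma(\Hb)\cup\sigma(\Hv)$, and so $E\in\Sigma(V)$.

Thus the indicator functions of $\sigma(H_{\Gamma_j})\cap\cG$ tend to zero almost everywhere. They are supported in a fixed bounded interval, and dominated convergence applies.\qed

\section{A determinant per unit length}\label{det}

Let $P_s$ be as in \eqref{PT}. Denote by $\fM$ the von Neumann algebra of essentially bounded measurable families $X=(X_s)_{s\in\R}$ such that
\[
X_s=P_sX_sP_s,\qquad U_vX_sU_v^*=X_{s+v_\perp}\quad(v\in\Lambda).
\]
Its unit is $P=(P_s)$. Put
\[
\tau(X)=\int_\R\Tr(\chi_0X_s\chi_0)\,ds .
\]
Then $\tau(P)=2\rho\operatorname{rank}p$ is finite. We have $\tau(X^*X)=\sum_v\int\|\chi_vX_s\chi_0\|_{\rm HS}^2\,ds$, and conjugating the $v$-th term by $U_v^*$ shows that this equals $\tau(XX^*)$. So $\tau$ is a finite, faithful, normal trace.

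The logarithm of the Fuglede-Kadison determinant is
\[
\ld X=\tau(\log|X|)\in[-\infty,\infty).
\]
We use the following facts \cite{FK,Brown}.
\begin{enumerate}
\item[(D1)] $\ld(XY)=\ld X+\ld Y$.
\item[(D2)] If $X$ depends holomorphically on complex parameters, then $\ld X$ is plurisubharmonic, or identically $-\infty$.
\item[(D3)] Where such a family is invertible, $\ld X$ is pluriharmonic, and $d\ld X=\Re\tau(X^{-1}dX)$.
\end{enumerate}

For $\kappa\in\C$, define $X^\kappa$ by $\chi_uX^\kappa\chi_v=e^{\kappa(u-v)_\parallel}\chi_uX\chi_v$. Let $B=B^*\in\fM$ have finite range, meaning that $\chi_uB\chi_v=0$ for large $|u-v|$. With $T$ given by \eqref{PT} for the cut $\Gamma(s)$, we set
\[
M(z,\mu)=P+PT^{-1}P\,(i-\mu B),\qquad \cL(z,\mu,\kappa)=\ld M(z,\mu)^\kappa .
\]
By \eqref{CT}, $M^\kappa\in\fM$ is holomorphic for $\dist(z,K)<\kappa_0$, $\mu\in\C$ and $|\Re\kappa|<\kappa_0$.

\begin{lemma}\label{convex}
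\begin{enumerate}
\item $\cL$ does not depend on $\Im\kappa$. As a function of $\kappa\in(-\kappa_0,\kappa_0)$, it is either finite and convex or identically $-\infty$.
\item Let $\kappa$ be real, and suppose that $H_{\Gamma(s)}-z-\mu B_s$ has an inverse $G_\mu$ on $L^2_\kappa$, bounded uniformly in $s$. Then near $(z,\mu,\kappa)$
\[
\cL=h(z,\mu)+m\Re\kappa,
\]
with $h$ pluriharmonic and $m$ constant. At the given point,
\begin{equation}\label{dmu}
\partial_{\Re\mu}\cL=-\Re\tau\big((PG_\mu P)^\kappa B^\kappa\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For imaginary $\kappa$, the map $X\mapsto X^\kappa$ is a $*$-automorphism which preserves $\tau$. A subharmonic function which depends only on $\Re\kappa$ is convex. This proves (1).

For (2), note that $H-z-\mu B=T+P(i-\mu B)$. The resolvent identity on $L^2_\kappa$ gives
\[
M^{-1}=P-PG_\mu P(i-\mu B),\qquad M^{-1}PT^{-1}P=PG_\mu P .
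\]
So $M^\kappa$ is invertible in $\fM$, and (D3) gives \eqref{dmu}. The derivative $\partial\cL/\partial\kappa$ is holomorphic in all variables, and it is real by (1). It is therefore locally constant.
\end{proof}

\section{Regular weights; proof of Proposition \ref{regular}}\label{proof-regular}

In this section $\mu=0$. The function $z\mapsto\cL(z,0,0)$ is subharmonic, and it is finite for non-real $z$. The set where it equals $-\infty$ is polar, so it meets $\R$ in a null set. Fix $E\in K$ outside this set. Write $M=M(E,0)$ and $\cL(\kappa)=\cL(E,0,\kappa)$. Then $\cL$ is a finite convex function on $(-\kappa_0,\kappa_0)$.

We show that each weight which is not regular produces a corner of $\cL$ of a definite size.

\begin{lemma}\label{shnol}
If $\eps\in(0,\kappa_0/4)$ is not regular at $E$, then for $\kappa=\eps$ or $\kappa=-\eps$ there are a cut $\Gamma$ and a function $\psi\ne0$ such that
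\begin{equation}\label{tempered}
(H_\Gamma-E)\psi=0,\qquad (1+|\xp|)^{-1}e^{\kappa\xp}\psi\in L^2 .
\end{equation}
\end{lemma}

\begin{proof}
The operators $H^{\pm\eps}_\Gamma-E$ are adjoint to each other, so they cannot both be bounded below uniformly in $\Gamma$. For one choice of $\kappa$ there are thus cuts $\Gamma_j$, of levels $s_j$, and unit vectors $\psi_j$ such that $r_j=(H^\kappa_{\Gamma_j}-E)\psi_j$ has norm at most $1/j$. By \eqref{weights}, a fixed fraction of the mass of $\psi_j$ lies in a layer $\{|x_\perp-s_j|\le C\}$, for large $j$.

Let $g_y=(1+|\xp-y|)^{-1}$. Comparing the integrals of both sides over $y\in\R$, we find $y=y_j$ with
\[
\|g_{y}\psi_j\|^2+j^2\|g_{y}r_j\|^2\le C'\|\psi_j\|^2_{L^2(S_{y}\cap\{|x_\perp-s_j|\le C\})} .
\]
Normalize so that the norm on the right equals one, and move the box near the origin by a magnetic translation. A subsequence converges in $L^2_{\rm loc}$ to a non-zero solution $\widetilde\psi$ of $(H_\Gamma^\kappa-E)\widetilde\psi=0$, for a limiting cut $\Gamma$, with $g_0\widetilde\psi\in L^2$. Take $\psi=e^{-\kappa\xp}\widetilde\psi$.
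\end{proof}

\begin{lemma}\label{corner}
Let $|\kappa|<\kappa_0/4$, and suppose that \eqref{tempered} has a solution $\psi\ne0$ for some cut $\Gamma$. Then, with $c_0$ from Lemma \ref{spacing},
\[
\cL(\kappa)\le\tfrac12\big(\cL(\kappa+\delta)+\cL(\kappa-\delta)\big)-c_0\,\delta\qquad\text{for }0<\delta<\kappa_0/4 .
\]
\end{lemma}

\begin{proof}
We conjugate $M^\kappa$ by a sawtooth weight. This leaves the determinant unchanged, while it turns copies of $\psi$ into approximate null vectors. Throughout, $\ell\to\infty$ along values given by Lemma \ref{spacing}.

\medskip\noindent{\it Step 1: the weight.} The heights $u_\perp$ of the sites with $|u_\parallel|\le4\ell$ are more than $c_0/\ell$ apart. So there is an interval $J$ of length $c_0/\ell$ such that $\Gamma(s')$ agrees with $\Gamma$ on $\{|\xp|\le4\ell\}$ for all $s'\in J$. Let
\[
\mathscr{P}_s=\{v\in\Lambda: s-v_\perp\in J\}.
\]
For $v\in\mathscr{P}_s$, the set $\Gamma(s)-v$ agrees with $\Gamma$ on $\{|\xp|\le4\ell\}$. By Lemma \ref{spacing}, the numbers $v_\parallel$, $v\in\mathscr{P}_s$, are more than $8\ell$ apart. Their gaps are bounded uniformly in $s$, since an irrational linear flow on $\R^2/\Lambda$ is minimal. Define
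\[
\phi_s(y)=-\delta\min_{v\in\mathscr{P}_s}|y-v_\parallel|,\qquad \Phi_s=\sum_{u\in\Lambda}\phi_s(u_\parallel)\chi_uP_s .
\]
We have
\begin{equation}\label{phi-cov}
\phi_s(y+v_\parallel)=\phi_{s-v_\perp}(y),\qquad v\in\Lambda,
\end{equation}
and so $\Phi\in\fM$. Put $Y=e^{\Phi}M^\kappa e^{-\Phi}$. By (D1), $\ld Y=\cL(\kappa)$. By \eqref{CT}, $\|\chi_uY\chi_v\|\le Ce^{-\kappa_0|u-v|/2}$, uniformly in $\ell$.

\medskip\noindent{\it Step 2: small singular values.} Let $\eta=\theta(2\ell+1-|\xp|)$. For $v\in\mathscr{P}_s$ set
\[
\psi_v=e^{-\kappa v_\parallel}U_v(\eta\psi),\qquad r_v=(H_{\Gamma(s)}-E)\psi_v,\qquad \omega=\sum_{u\in\Lambda}e^{\kappa u_\parallel+\phi_s(u_\parallel)}\chi_u .
\]
On the support of $\psi_v$ we have $\phi_s(\xp)=-\delta|\xp-v_\parallel|$, and the potentials of $\Gamma(s)$ and $\Gamma+v$ differ there by $O(e^{-a\ell})$. By \eqref{tempered},
\[
\|\omega\psi_v\|\ge c>0,\qquad \|\omega r_v\|\le C\ell e^{-2\delta\ell}.
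\]
The identity $\psi_v=T^{-1}(r_v-iP\psi_v)$ and \eqref{weights} give $\|\omega P\psi_v\|\ge c'>0$. The identity also gives $MP\psi_v=PT^{-1}r_v$, that is,
\[
Y(\omega P\psi_v)=P\,(\omega T^{-1}\omega^{-1})\,\omega r_v .
\]
The vectors $\omega P\psi_v$, $v\in\mathscr{P}_s$, have disjoint supports, and so do the vectors $\omega r_v$. Let $F_s$ be the orthogonal projection onto the closed span of the former. It follows that $\|Y_sF_s\|\le e^{-\delta\ell}$ for large $\ell$.

The family $F=(F_s)$ belongs to $\fM$. If $f_{s'}$ denotes the unit vector along $\omega P\psi_0$ at level $s'\in J$, then
\[
\tau(F)=\sum_{v\in\Lambda}\int_J\|\chi_{-v}f_{s'}\|^2\,ds'=|J|=c_0/\ell .
\]
The range of $F$ intersects the range of ${\bf 1}_{(e^{-\delta\ell},\infty)}(|Y|)$ trivially. Hence $\tau({\bf 1}_{[0,e^{-\delta\ell}]}(|Y|))\ge c_0/\ell$. For fixed $\gamma\in(0,1)$ and large $\ell$ we obtain
\begin{equation}\label{gain}
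\cL(\kappa)=\tau(\log|Y|)\le\tau\big(\log\max(|Y|,\gamma)\big)-\frac{c_0}{\ell}\big(\delta\ell-|\log\gamma|\big).
\end{equation}

\medskip\noindent{\it Step 3: the two slopes are equally frequent.} Fix $R$, and let $\mathscr{S}$ be the set of $s$ for which $\phi_s$ is not affine on $[-R,R]$. Take any $k$ lattice vectors with $|v_\perp|\le1$ whose parallel components are more than $2R$ apart. The corners of $\phi_s$ are at least $4\ell$ apart. So by \eqref{phi-cov}, the $k$ sets $\mathscr{S}+v_\perp$ are disjoint for large $\ell$. As $k$ is arbitrary, the measure of $\mathscr{S}$ in any bounded interval tends to zero.

Let $\varsigma(s)=\phi_s'(0)/\delta\in\{\pm1\}$, and let $\bar\varsigma$ be a weak-$*$ limit point of these functions. By the above and \eqref{phi-cov}, $\bar\varsigma$ is invariant under translation by every $v_\perp$. It is therefore constant. For a basis $v,v'$ of $\Lambda$, the expression
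\[
\int_0^{-v'_\perp}\big(\phi_{s-v_\perp}(0)-\phi_s(0)\big)\,ds
\]
is symmetric in $v$ and $v'$, as one sees by writing it in terms of a primitive of $s\mapsto\phi_s(0)$. The integrand equals $\phi_s(v_\parallel)-\phi_s(0)$, so the expression tends to $-\delta\bar\varsigma\,v_\parallel v'_\perp$. Since $v_\parallel v'_\perp\ne v'_\parallel v_\perp$, we get $\bar\varsigma=0$. Thus $\varsigma\to0$ weak-$*$.

\medskip\noindent{\it Step 4: conclusion.} Expand $\Tr(\chi_0|Y_s|^{2k}\chi_0)$ as a sum over closed paths of cells. If $s\notin\mathscr{S}$, the paths which stay in $\{|u_\parallel|\le R\}$ contribute exactly as they do for $M_s^{\kappa+\delta\varsigma(s)}$. The other paths contribute $O(e^{-cR})$. By Step 3,
\[
\tau\big(g(|Y|)\big)\ \longrightarrow\ \tfrac12\tau\big(g(|M^{\kappa+\delta}|)\big)+\tfrac12\tau\big(g(|M^{\kappa-\delta}|)\big)
\]
for even polynomials $g$. The norms $\|Y\|$ are bounded, so this extends to all continuous $g$. Now let $\ell\to\infty$ and then $\gamma\to0$ in \eqref{gain}.
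\end{proof}

By the two lemmas, if $\eps<\kappa_0/4$ is not regular at $E$, then the derivative of $\cL$ jumps by at least $2c_0$ at $\eps$ or at $-\eps$. This derivative is monotone and bounded on $[-\kappa_0/4,\kappa_0/4]$, so there are only finitely many such jumps. Proposition \ref{regular} is proved.\qed

\section{Boundary values of the resolvent; proof of Proposition \ref{kotani}}\label{proof-kotani}

Write $Z=Z(\cD,\eps)$. By polarization and the relation $G^+(E)^*=G^-(E)$, it suffices to prove, for $0\neq\xi\in L^2_c$, that
\begin{equation}\label{goal}
\Re\langle\xi,G_\Gamma(E+i0)\xi\rangle=\Re\langle\xi,G_\Gamma^+(E)\xi\rangle\qquad\text{for a.e. }E\in Z .
\end{equation}
We first prove this on average over the level of the cut.

Let $s_0$ be the level of $\Gamma$. Enlarge $\rho$ and $p$ so that $\xi\in\operatorname{Ran}P_s$ for $|s-s_0|\le1$; by Lemma \ref{layer} this does not affect $\kappa_0$. For an interval $J\subset[s_0-1,s_0+1]$, let
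\[
B_s=b\sum_{v\in\Lambda,\ s-v_\perp\in J}\langle U_v\xi,\cdot\rangle\,U_v\xi,
\]
with $b>0$ chosen so that $\|B\|\le1$. Put
\[
F_J(z)=\frac1{|J|}\int_J\langle\xi,G_{\Gamma(s)}(z)\xi\rangle\,ds,\qquad F^+_J(z)=\frac1{|J|}\int_J\langle\xi,G^+_{\Gamma(s)}(z)\xi\rangle\,ds .
\]

\subsection{A nonnegative function which vanishes on $Z$}

By Lemma \ref{convex}(2), $\cL=h(z,\mu)+m\Re\kappa$ near $\cD\times\{0\}\times\{\eps\}$. Near $\cD\times\{0\}$ define
\[
u(z,\mu)=\cL(z,\mu,0)-h(z,\mu).
\]
This function takes the place of the sum of the small Lyapunov exponents. It has the following properties.
\begin{enumerate}
\item[(a)] $u\ge0$, since the convex function $\cL(z,\mu,\cdot)$ lies above its tangent at $\eps$.
\item[(b)] $u(E,0)=0$ for $E\in Z$. Indeed, $\cL(E,0,\cdot)$ is affine on $(0,\eps]$ by Lemma \ref{convex}(2), and it is continuous at $0$.
\item[(c)] $u$ is pluriharmonic where $|\Im z|>|\Im\mu|$, since $H-z-\mu B$ is invertible there. The function $u_0=u(\cdot,0)$ is subharmonic on $\cD$.
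\item[(d)] $\partial_{\Re\mu}u(z,0)=-b|J|\Re\big(F_J(z)-F_J^+(z)\big)$ for $z\in\cD_+$. This follows from \eqref{dmu}, after translating each term of $B_s$ to the origin.
\end{enumerate}

\subsection{The derivative in $\mu$ vanishes at the boundary}

By (c), $u_0$ is locally the sum of a harmonic function and the logarithmic potential of a finite measure on $\R$. So $\nabla u_0$ has a finite nontangential limit from $\cD_+$ at almost every real point. Let $E\in Z$ be such a point.

By (a), (b) and upper semicontinuity, $u_0(z)\to0$ as $z\to E$. Integrating the gradient along rays, we see that $u_0(E+t\zeta)/t$ tends to a real linear function of $\zeta\in\C_+$ as $t\downarrow0$. The limit is nonnegative, so it equals $c\Im\zeta$ for some $c\ge0$.

Consider
\[
u_t(\zeta_1,\zeta_2)=\frac1t\,u\Big(E+t\,\frac{\zeta_1+\zeta_2}{2},\ t\,\frac{\zeta_1-\zeta_2}{2}\Big).
\]
On any compact subset of $\C_+^2$, this function is nonnegative and pluriharmonic for small $t$. Also $u_t(i,i)\to c$. By Harnack's inequality, every sequence $t\downarrow0$ has a subsequence along which $u_t$ converges, with its derivatives, to a nonnegative pluriharmonic function $u_*$ on $\C_+^2$. We have $u_*(\zeta,\zeta)=c\Im\zeta$.

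Let $g_k\in\C$ be the gradient of $u_*$ in the variable $\zeta_k$ at $(i,i)$. Then $g_1+g_2=ic$. If $m_1,m_2$ are automorphisms of $\C_+$ which fix $i$, then $u_*(m_1(\zeta),m_2(\zeta))$ is nonnegative and harmonic, with value $c$ at $i$. By Harnack's inequality its gradient at $i$ has length at most $c$. The derivatives $m_k'(i)$ are arbitrary unimodular numbers, and therefore
\[
|g_1|+|g_2|\le c=|g_1+g_2| .
\]
It follows that $g_1$ and $g_2$ are purely imaginary. Along the subsequence, $\partial_{\Re\mu}u(E+it,0)\to\Re(g_1-g_2)=0$. By (d),
\begin{equation}\label{averaged}
\Re F_J(E+i0)=\Re F_J^+(E)\qquad\text{for a.e. }E\in Z .
\end{equation}

\subsection{Passage to a single cut}

This step follows Kotani \cite{K89}. Take $J_k=(s_0-1/k,s_0)$ if $\Gamma=\Gamma(s_0)$, and $J_k=(s_0,s_0+1/k)$ if $\Gamma=\Gamma(s_0+)$. Then $F_{J_k}\to F=\langle\xi,G_\Gamma\xi\rangle$ locally uniformly on $\C_+$, and $F^+_{J_k}\to F^+=\langle\xi,G^+_\Gamma\xi\rangle$ locally uniformly on $\cD$.

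For real $t$, the harmonic functions $\arg(F_{J_k}-t)$ take values in $(0,\pi)$ and converge to $\arg(F-t)$. So their boundary values converge weak-$*$ in $L^\infty(\R)$. Let $Z'$ be a compact subset of $Z\cap\{\Re F^+>t\}$. By \eqref{averaged}, for large $k$ the boundary value of $\arg(F_{J_k}-t)$ is at most $\pi/2$ almost everywhere on $Z'$. The same is then true of $\arg(F-t)$. Hence $\Re F(E+i0)\ge t$ almost everywhere on $Z\cap\{\Re F^+>t\}$.

In the same way, $\Re F(E+i0)\le t$ almost everywhere on $Z\cap\{\Re F^+<t\}$. Letting $t$ run through the rationals gives \eqref{goal}.\qed

\appendix

\section{Edge conductance; proof of Proposition \ref{bec}}\label{appendix}

The argument is an adaptation of \cite{EG,EGS} to our geometry.

Let $F\in C_c^\infty(\R)$ equal $\int_E^\infty f$ on a half-line whose interior contains the spectra of $H_\Gamma$, $\Hb$ and $\Hv$. Let $\widetilde F$ be a compactly supported almost analytic extension, and write
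\[
\mathscr{I}[X]=\frac1\pi\int\bar\partial\widetilde F(z)\,X(z)\,d^2z .
\]
By the Helffer-Sj\"ostrand formula, $F(H)=\mathscr{I}[G]$ and $f(H)=\mathscr{I}[G^2]$.

Elliptic regularity and the Combes-Thomas estimate bound $\chi_uG\chi_v$ in the Schatten class $\mathfrak{S}_{3/2}$, and $\chi_u\nabla_AG\chi_v$ in $\mathfrak{S}_3$, by $C|\Im z|^{-C}e^{-c|\Im z||u-v|}$. Put $\alpha=[H,\theta(\xp)]$ and $\eta=\eta_R$. The operator $\alpha$ is supported in a strip perpendicular to the edge, while $\eta$ and $[H,\eta]$ are supported in strips parallel to it. Summing over cells, we find that $G^2\alpha\eta$, $G\alpha\eta G$ and $G\alpha G[H,\eta]G$ are trace class, with norms polynomial in $|\Im z|^{-1}$. For the last operator the bound is uniform in $R$.

From $[\eta,G]=G[H,\eta]G$ and $G\alpha G=[\theta(\xp),G]$ we obtain
\[
\Tr\big(f(H)\alpha\eta\big)=\mathscr{I}\big[\Tr G\alpha\eta G\big]=\Tr\big([\theta(\xp),F(H)]\eta\big)+\mathscr{I}\big[\Tr G\alpha G[H,\eta]G\big].
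\]
The first term on the right equals $\sum_v\Tr[\theta(\xp),\chi_vF(H)\eta\chi_v]$. It vanishes because each $\chi_vF(H)\chi_v$ is trace class.

In the second term, $[H,\eta]=[H,\theta(x_\perp+R)]-[H,\theta(x_\perp-R)]$. The two resulting traces are concentrated near points at distance about $R$ from the edge, in the vacuum and in the bulk respectively. By the resolvent identity and dominated convergence, we may replace $H$ in them by $\Hv$ and $\Hb$, with an error which tends to zero as $R\to\infty$. Since $j_0=i\alpha$, the proposition follows from \eqref{Hall} once we show that, for $H=\Hv$ or $\Hb$,
\begin{equation}\label{kubo}
\mathscr{I}\big[\Tr G[H,\vartheta_1]G[H,\vartheta_2]G\big]=-\Tr P_F\big[[P_F,\vartheta_1],[P_F,\vartheta_2]\big],
\end{equation}
where $\vartheta_1=\theta(\xp)$ and $\vartheta_2$ is a translate of $\theta(x_\perp)$.

For these operators $\cG$ is free of spectrum. So $\mathscr{I}$ reduces to a contour integral around the spectrum below $\cG$, and $\mathscr{I}[G]=P_F$. Put $P_F^\perp=1-P_F$, and write
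\[
G[H,\vartheta_1]G[H,\vartheta_2]G=G\alpha\vartheta_2G-[\vartheta_1,G]\vartheta_2 .
\]
The two diagonal blocks of $\mathscr{I}[G\alpha\vartheta_2G]$ with respect to $P_F$ vanish. Indeed, $P_F^\perp G$ is holomorphic inside the contour, while $P_FG$ is holomorphic outside it and is $O(|z|^{-1})$. Therefore the left side of \eqref{kubo} equals
\[
\Tr(P_F\vartheta_1P_F^\perp\vartheta_2P_F)-\Tr(P_F^\perp\vartheta_1P_F\vartheta_2P_F^\perp)=\Tr(P_F\vartheta_1P_F^\perp\vartheta_2P_F)-\Tr(P_F\vartheta_2P_F^\perp\vartheta_1P_F).
\]
Here we used that $\Tr XY=\Tr YX$ when both products are trace class. The last expression is the right side of \eqref{kubo}.\qed

\end{document}
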